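# Memory loss and the local limit theorem for products of random matrices under the optimal moment condition

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the local limit theorem for strongly irreducible products of i.i.d. invertible matrices, in every dimension, under a finite second moment. It holds for matrix norms, norms of vectors and the spectral radius without proximality, and for coefficients and traces with proximality. We obtain the same result for the Cartan, Jordan and Iwasawa projections in real semisimple groups. More generally, with no moment assumption, any nondegenerate weak limit theorem for these products implies the corresponding local limit theorem.

## 1. Introduction

Let $\mathbb K=\mathbb R$ or $\mathbb C$. Let $g_1,g_2,\dots$ be i.i.d. with law $\mu$ on $GL_d(\mathbb K)$, and put $Z_n=g_n\cdots g_1$. Let $\Gamma$ be the semigroup generated by $\operatorname{supp}\mu$ and the identity. It is *strongly irreducible* if it preserves no finite union of proper nonzero subspaces. It is *proximal* if it contains a matrix with exactly one eigenvalue of maximal modulus, counted with multiplicity. Write $\ell(g)=\log\max(\|g\|,\|g^{-1}\|)$, and let $\rho$ denote the spectral radius.

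### Previous results

Suppose that $\Gamma\subset GL_d(\mathbb R)$ is strongly irreducible and has unbounded image in $PGL_d$. Benoist and Quint [3, Theorem 1.1] proved that if $\mathbb E\ell(g_1)^2<\infty$, then
$$(\log\|Z_n\|-n\lambda_\mu)/\sqrt n\Rightarrow\mathcal N(0,\upsilon^2),\qquad \upsilon>0. \tag{1}$$
In the proximal case, Cai, Shao, Xiao and Zhang [6] recently obtained Berry–Esseen bounds under the optimal moments, and Péneau [16] obtained stable limits.

The local limit theorem has required much stronger moments.

* Under an **exponential moment** for $\ell(g_1)$, it is due to Le Page [13] in the proximal case. Guivarc'h [12] and Benoist–Quint [4] removed his non-arithmeticity hypothesis and treated semisimple groups. Coefficients are treated in [8, 10].
* In 2026, Grama, Quint and Xiao [11] removed proximality and allowed any matrix norm. Barrientos and Malicet [1] treated reducible products with a simple top exponent. Both papers assume an exponential moment.
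* For $SL_2(\mathbb C)$, Dinh, Kaufmann and Wu [7] proved the theorem under a second moment for $\log\|Z_nv\|$, and under a third moment for coefficients.
* For positive matrices, Mei and Liu [14] proved a stable local limit theorem.

To my knowledge, the second-moment theorem was open for general strongly irreducible products in dimension $d\ge3$, even in the proximal case.

### New results

**Theorem A.** Suppose that $\Gamma\subset GL_d(\mathbb K)$ is strongly irreducible, that its image in $PGL_d(\mathbb K)$ is unbounded, and that $\mathbb E\ell(g_1)^2<\infty$. Let $Y_n$ be one of the following:

1. $\log\|Z_n\|'$, for any norm $\|\cdot\|'$ on matrices;
2. $\log\|Z_nv\|'$, for any norm $\|\cdot\|'$ on $\mathbb K^d$ and any unit vector $v$;
3. $\log\rho(Z_n)$;
4. if $\Gamma$ is proximal, $\log|\operatorname{tr}(MZ_n)|$ with $\|M\|=1$. This includes coefficients and the trace.

Then, for every bounded interval $I$, uniformly in $v$ and $M$,
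$$\sup_{y\in\mathbb R}\Big|\upsilon\sqrt{2\pi n}\;\mathbb P(Y_n-n\lambda_\mu\in y+I)-|I|\,e^{-y^2/(2\upsilon^2n)}\Big|\longrightarrow0 .$$

Next let $G$ be the group of real points of a connected semisimple algebraic group of real rank $r\ge1$, with Cartan subspace $\mathfrak a\cong\mathbb R^r$. Write $\kappa$ for the Cartan projection, $\lambda$ for the Jordan projection and $\sigma$ for the Iwasawa cocycle. For $SL_d(\mathbb R)$, the vectors $\kappa$ and $\lambda$ list the logarithms of the singular values and of the moduli of the eigenvalues.

**Theorem B.** Let $\mu$ be a probability measure on $G$ with $\Gamma$ Zariski dense and $\mathbb E|\kappa(g_1)|^2<\infty$. Let $p$ be the density of the nondegenerate Gaussian limit of $(\kappa(Z_n)-n\lambda_\mu)/\sqrt n$, given by [3, Theorem 4.16]. Let $Y_n$ be $\kappa(Z_n)$, $\lambda(Z_n)$ or $\sigma(Z_n,\xi)$. Then, for every bounded Borel set $B\subset\mathfrak a$ with null boundary, uniformly in the flag $\xi$,
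$$\sup_{y\in\mathfrak a}\big|n^{r/2}\,\mathbb P(Y_n-n\lambda_\mu\in y+B)-|B|\,p(y/\sqrt n)\big|\longrightarrow0 .$$

**Theorem C.** In Theorem A (where we set $r=1$) or Theorem B, drop the moment assumption. Assume instead that for some $b_n$ and some nondecreasing positive $a_n\to\infty$, the sequence $(\log\|Z_n\|-b_n)/a_n$, respectively $(\kappa(Z_n)-b_n)/a_n$, converges to a law not carried by an affine hyperplane. Then this law has a bounded continuous density $p$. For the same $Y_n$ and $B$, with the same uniformity,
$$\sup_y\big|a_n^r\,\mathbb P(Y_n-b_n\in y+B)-|B|\,p(y/a_n)\big|\longrightarrow0 .$$

By [16], the hypothesis of Theorem C holds for every strongly irreducible proximal $\mu$ on $SL_d(\mathbb K)$ for which $\log\|g_1\|$ has infinite variance and lies in the domain of attraction of a stable law. This gives the stable local limit theorem for these products.

The exponent $2$ in Theorem A cannot be lowered. Multiply each $g_i$ by an independent scalar $e^{\xi_i}$, where the $\xi_i$ are i.i.d. with infinite variance and all moments of order less than $2$. Then $\sup_y\mathbb P(Y_n\in y+I)=o(n^{-1/2})$, because this is classical for $\xi_1+\dots+\xi_n$.

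### Method

Merlet [15] proved a second-moment local limit theorem for max-plus and topical operators with the *memory loss property*: some product has rank one with positive probability. Such a block separates what precedes it from what follows it. He splits the process into an additive part and a projective part, and derives a spectral gap from this separation.

Invertible matrices never lose memory exactly, but a long normalized product is close to a matrix of minimal rank. We use this with no rate of convergence. Cut $Z_n$ into three independent blocks. Memory loss implies that any large cancellation between them is detected by only two blocks (Lemma 3). The remaining block is still free and supplies anticoncentration. This gives the sharp upper bound by recursion (Proposition 6). An $L^\infty\times L^2\times L^2$ estimate, as in the ternary circle method, then replaces the spectral gap.

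A recursive concentration estimate also appears in [6], for censored $m$-dependent approximations under a $2+\delta$ moment. The use of equicontinuous transfer operators goes back to Guivarc'h and Raugi. Treating the process as additive up to a controlled defect follows the viewpoint of Mathieu and Sisto.

## 2. A general theorem

Let $V_1,\dots,V_r$ be Euclidean or Hermitian spaces, and let $\|\cdot\|$ denote operator norms. Let $\mathcal E$ be the set of tuples $m=(m^{(1)},\dots,m^{(r)})$ with $0\ne m^{(j)}\in\operatorname{End}(V_j)$. Tuples are multiplied componentwise. Put
$$F(m)=(\log\|m^{(j)}\|)_j,\qquad [m]=(m^{(j)}/\|m^{(j)}\|)_j,\qquad e^sm=(e^{s_j}m^{(j)})_j\quad(s\in\mathbb R^r).$$
The set $\mathbb S=\{[m]:m\in\mathcal E\}$ is compact. On $\mathbb R^r$ we use the sup norm $|\cdot|$, and we write $Q_T=[-T,T]^r$.

Now let $\mu$ be a probability measure on $\prod_jGL(V_j)$, with $Z_n$ and $\Gamma$ as before. Set $\ell(g)=\max_j\ell(g^{(j)})$. Multiplying $m$ by $g$ on either side changes $F(m)$ by at most $\ell(g)$.

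Let $\mathcal C$ be the closure in $\mathcal E$ of $\{e^sg:s\in\mathbb R^r,\ g\in\Gamma\}$. A *character of frequency* $t\in\mathbb R^r$ is a continuous map $\chi$ from $\mathcal C$ to the unit circle such that
$$\chi(e^sc)=e^{i\langle t,s\rangle}\chi(c),\qquad \chi(cc')=\chi(c)\chi(c')\ \text{ whenever }cc'\in\mathcal E .$$

Through Section 6 we assume:

* **(I)** $\Gamma$ acts strongly irreducibly on each $V_j$.
* **(N)** No character of nonzero frequency is constant on $\operatorname{supp}\mu$.
* **(W)** For some $b_n$ and some nondecreasing positive $a_n\to\infty$, the sequence $(F(Z_n)-b_n)/a_n$ converges to a law $\nu$ not carried by an affine hyperplane.

**Observables.** Let $X_j$ be the closure of $\{[g]^{(j)}:g\in\Gamma\}$. Let $k_j$ be the least rank of an element of $X_j$, and let $X_j^0$ be the compact set of elements of $X_j$ of that rank. If $\Gamma$ is proximal on $V_j$, then $k_j=1$.

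Fix any second norm $\|\cdot\|'$ on $\operatorname{End}(V_j)$. Let $\mathcal F_j$ consist of the following functions of $m\in\operatorname{End}(V_j)$, with parameters $u\in X_j$ and $\|M\|=1$:

* type 1: $\|umM\|$ and $\|umM\|'$;
* type 2: $\rho(um)$;
* type 3, only if $k_j=1$: $|\operatorname{tr}(Mm)|$.

For $\Phi\in\mathcal F=\prod_j\mathcal F_j$, put $L_\Phi(m)=(\log\Phi_j(m^{(j)}))_j$. The map $F$ is one of the $L_\Phi$. Test functions are taken to vanish at points with a coordinate $-\infty$.

The family $\mathcal F$ is compact for uniform convergence on unit balls. All $\Phi_j$ are bounded there by some $K\ge1$. Since $\rho(ab)=\rho(ba)$ and $\operatorname{tr}(ab)=\operatorname{tr}(ba)$, the family has the following invariance:
$$\text{for }\Phi\in\mathcal F,\ g,h\in\Gamma,\text{ there are }\Phi'\in\mathcal F,\ s\in\mathbb R^r\text{ with }L_\Phi(gmh)=s+L_{\Phi'}(m)\text{ for all }m. \tag{2}$$

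**Theorem 1.** Under (I), (N) and (W), the law $\nu$ has a bounded continuous density $p$. For all $f\in C_c(\mathbb R^r)$ and $w\in C(\mathbb S)$,
$$\sup_{\Phi\in\mathcal F}\sup_{y\in\mathbb R^r}\Big|a_n^r\,\mathbb E\big[w([Z_n])f(L_\Phi(Z_n)-y)\big]-p\Big(\frac{y-b_n}{a_n}\Big)\,\mathbb E\big[w([Z_n])\big]\int f\Big|\longrightarrow0 .$$

## 3. Memory loss

We use a classical theorem of Furstenberg and Guivarc'h–Raugi, which needs no moment assumption ([5, Part A, Theorem III.3.1], [4, §4.2]).

> Suppose that $\Gamma$ is strongly irreducible on $V$, with minimal rank $k$ as above. Almost surely, all limit points of $[g_1\cdots g_n]$ have rank $k$ and the same image $\mathcal U$. For every $v\neq0$, $\mathbb P(v\perp\mathcal U)=0$.

**Lemma 2.** For each $j$, $\operatorname{dist}([Z_n]^{(j)},X_j^0)\to0$ in probability. Moreover, as $\varepsilon\to0$,
$$\tau(\varepsilon):=\sup_{j,\ n,\ \|M\|=1}\Big(\mathbb P\big(\|M[Z_n]^{(j)}\|\le\varepsilon\big)+\mathbb P\big(\|[Z_n]^{(j)}M\|\le\varepsilon\big)\Big)\longrightarrow0 .$$

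*Proof.* Drop the index $j$. The product $\tilde Z_n=g_1\cdots g_n$ has the law of $Z_n$, which gives the first assertion.

For each $M$ of norm one there is a unit vector $v$ such that $\|Mm\|\ge\|m^*v\|$ for all $m$. Suppose that $\mathbb P(\|[\tilde Z_{n_i}]^*v_i\|\le\varepsilon_i)\ge c>0$, with $\varepsilon_i\to0$ and unit vectors $v_i\to v$. Since $\|[\tilde Z_n]^*v_i\|\ge e^{-2\ell(\tilde Z_n)}$, we must have $n_i\to\infty$. With probability at least $c$, infinitely many of these events occur, and then $v\perp\mathcal U$. This is a contradiction.

The second term is handled by applying the same argument to the adjoint measure, which is also strongly irreducible. ∎

For $n\ge12$, write $n=n_1+n_2+n_3$ with $n_i\in\{\lfloor n/3\rfloor,\lceil n/3\rceil\}$. Thus $n/4\le n_i<n$. Split $Z_n=A_1A_2A_3$ into independent blocks of these lengths, and put
$$x_i=[A_i],\qquad S_n=F(A_1)+F(A_2)+F(A_3).$$
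By homogeneity,
$$L_\Phi(Z_n)=S_n+L_\Phi(x_1x_2x_3),\qquad [Z_n]=[x_1x_2x_3]. \tag{3}$$

**Lemma 3 (two blocks detect every cancellation).** For every $\eta>0$ there are $\delta\in(0,1)$ and $n_0$ with the following property. For $n\ge n_0$ and $\Phi\in\mathcal F$, there are events $E_1,E_2,E_3$ such that:

* $E_i$ is determined by the two blocks other than $A_i$, and $\mathbb P(E_i)\le\eta$;
* outside $E_1\cup E_2\cup E_3$, we have $\Phi_j((x_1x_2x_3)^{(j)})\ge\delta$ for all $j$.

*Proof.* By a union bound we may assume $r=1$. The set $\mathbb R_{\ge0}X$ is a semigroup whose nonzero elements have rank at least $k$. Hence
$$a\in X^0,\quad z\in\mathbb R_{\ge0}X,\quad za\ne0\quad\Longrightarrow\quad z\text{ is injective on }\operatorname{Im}a. \tag{4}$$
According to whether $\Phi$ has type 1, 2 or 3, define
$$h(a,c)=\|ua\|\,\|cM\|,\qquad h(a,c)=\|cua\|,\qquad h(a,c)=\|cMa\| .$$

*Claim: if $a,b,c\in X^0$ satisfy $ab\ne0$, $bc\ne0$ and $h(a,c)>0$, then $\Phi(abc)>0$.*

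By (4), $b$ maps $\operatorname{Im}c$ bijectively onto $\operatorname{Im}b$, and $a$ maps $\operatorname{Im}b$ bijectively onto $\operatorname{Im}a$.

* In type 1, $cM$ is nonzero with image in $\operatorname{Im}c$, and $u$ is injective on $\operatorname{Im}a$. So $uabcM\neq0$.
* In type 2, (4) shows that $cu$ maps $\operatorname{Im}a$ injectively into $\operatorname{Im}c$. So $abcu$ restricts to an automorphism of $\operatorname{Im}a$, and $\rho(uabc)=\rho(abcu)>0$.
* In type 3, $cM$ maps the line $\operatorname{Im}a$ onto the line $\operatorname{Im}c$. So the rank-one map $abcM$ has a nonzero eigenvalue, which equals its trace.

This proves the claim.

The parameters $u,M$ range over compact sets. By the claim and compactness, for every $\varepsilon>0$ there is $\delta\in(0,1)$, independent of $\Phi$, such that $\Phi(abc)\ge\delta$ whenever $a,b,c\in X$ satisfy the six conditions
$$\|ab\|\ge\varepsilon,\quad\|bc\|\ge\varepsilon,\quad h(a,c)\ge\varepsilon^2,\quad \operatorname{dist}(a,X^0),\ \operatorname{dist}(b,X^0),\ \operatorname{dist}(c,X^0)\le\delta .$$

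Apply this to $(x_1,x_2,x_3)$. By independence, each of the first two conditions fails with probability at most $\tau(\varepsilon)$. The third fails with probability at most $2\tau(\varepsilon)$; for example, $\|x_3Mx_1\|=\|Mx_1\|\,\|x_3[Mx_1]\|$.

Choose $\varepsilon$ with $4\tau(\varepsilon)\le\eta/2$. By Lemma 2, the last three conditions fail with total probability at most $\eta/2$ for large $n$. Each of the six conditions omits some block $A_i$, and we include its failure in the corresponding $E_i$. ∎

## 4. The sharp upper bound

Let $\varphi_n(t)=\mathbb Ee^{i\langle t,F(Z_n)\rangle}$, and let $\psi$ be the characteristic function of $\nu$. For independent blocks $A,A'$, the defect
$$F(AA')-F(A)-F(A')=F([A][A'])$$
is tight by Lemma 2, uniformly in their lengths. So there is a nondecreasing function $\omega$ with $\omega(0+)=0$ and
$$|\varphi_{n+m}(t)-\varphi_n(t)\varphi_m(t)|\le\omega(|t|)\qquad\text{for all }n,m,t. \tag{5}$$

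**Lemma 4.** We have $D:=\sup_na_{4n}/a_n<\infty$. The function $\psi$ is integrable and tends to $0$ at infinity. In particular, $\nu$ has a bounded continuous density $p$.

*Proof.* Since the defect is tight, $(F(Z_{2n})-2b_n)/a_n\Rightarrow\nu*\nu$. Convergence of types, applied to the first coordinate, gives $a_{2n}/a_n\to c\in[1,\infty)$. Thus $D<\infty$ and $|\psi(cs)|=|\psi(s)|^2$.

By (W), the closed subgroup $\{|\psi|=1\}$ contains no line, so it is discrete. Hence $0<|\psi|<1$ on a punctured neighbourhood of $0$. It follows that $c>1$, and that $|\psi|\le q<1$ on some shell $\varepsilon\le|s|\le c\varepsilon$. On the dilate of this shell by $c^l$ we then have $|\psi|\le q^{2^l}$. ∎

**Lemma 5.** For every $\eta\in(0,\frac12]$ there are $R,\beta>0$ such that $|\varphi_n(t)|\le\eta$ whenever $R/a_n\le|t|\le\beta$.

*Proof.* Choose $R$ with $|\psi(s)|\le\eta/2$ for $|s|\ge R$. By (W), there is $m_0\ge1$ such that
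$$|\varphi_m(s/a_m)|\le\eta\qquad\text{for }m\ge m_0,\ R\le|s|\le DR .$$
Choose $\beta$ with $\omega(\beta)\le\eta/2$ and $\beta a_{m_0}<R$.

Fix $0<|t|\le\beta$, and let $l$ be the least integer with $a_l|t|\ge R$. Then $l>m_0$. For $l\le m<2l$ we have $a_m\le a_{4(l-1)}\le Da_{l-1}$. Therefore $R\le a_m|t|\le DR$, and $|\varphi_m(t)|\le\eta$. For $m\ge2l$, induction and (5) give
$$|\varphi_m(t)|\le|\varphi_l(t)|\,|\varphi_{m-l}(t)|+\eta/2\le\eta^2+\eta/2\le\eta .\qquad∎$$

We need two inequalities of Esseen type. Let $Y$ be a random vector, $\zeta$ a random variable with $|\zeta|\le1$, and $T>0$. With $C_r$ depending only on $r$,
$$\sup_y\mathbb P(Y\in y+Q_{2T})\le C_rT^r\int_{Q_{1/T}}|\mathbb Ee^{i\langle t,Y\rangle}|\,dt, \tag{6}$$
$$T^r\int_{Q_{1/T}}\big|\mathbb E[\zeta e^{i\langle t,Y\rangle}]\big|^2dt\le C_r\sup_y\mathbb P(Y\in y+Q_T). \tag{7}$$
To prove them, let $\Delta(z)=\prod_j(1-|z_j|)_+$. Its Fourier transform $\hat\Delta$ is nonnegative, and strictly positive on $Q_2$. The inequalities follow from the identities
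$$\mathbb E\hat\Delta\Big(\frac{Y-y}T\Big)=T^r\!\int\Delta(Tt)\,\mathbb Ee^{i\langle t,Y-y\rangle}dt,$$
$$T^r\!\int\big|\mathbb E[\zeta e^{i\langle t,Y\rangle}]\big|^2\hat\Delta(Tt)\,dt=(2\pi)^r\,\mathbb E\Big[\zeta\overline{\zeta'}\,\Delta\Big(\frac{Y-Y'}T\Big)\Big],$$
where $(\zeta',Y')$ is an independent copy of $(\zeta,Y)$.

**Proposition 6.** For every $T>0$,
$$c_n(T):=\sup_{\Phi\in\mathcal F}\sup_y\mathbb P\big(L_\Phi(Z_n)\in y+Q_T\big)=O(a_n^{-r}).$$

*Proof.* By covering, it suffices to prove this for one $T$. Set $\eta=\big(2(3+C_r^2)D^r\big)^{-1}$. Take $\delta,n_0$ from Lemma 3 and $R,\beta$ from Lemma 5. Then fix
$$T\ge\max(|\log\delta|,\ \log K,\ 1/\beta).$$
Let $n\ge\max(n_0,12)$, and put $c^*=\max_ic_{n_i}(T)$.

Condition on the two blocks other than $A_i$. This determines $E_i$, and $Z_n=gA_ih$ with fixed $g,h\in\Gamma$. By (2),
$$\mathbb P\big(E_i\cap\{L_\Phi(Z_n)\in y+Q_T\}\big)\le\mathbb P(E_i)\,c_{n_i}(T). \tag{8}$$
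Outside $\bigcup_iE_i$, (3) gives $L_\Phi(Z_n)-S_n\in Q_T$. Applying (6) to $S_n$, we obtain
$$c_n(T)\le3\eta c^*+C_rT^r\int_{Q_{1/T}}|\varphi_{n_1}\varphi_{n_2}\varphi_{n_3}|\,dt .$$

The region $|t|\le R/a_{n_1}$ has volume $(2R/a_{n_1})^r$. On the rest of $Q_{1/T}$, Lemma 5 gives $|\varphi_{n_1}|\le\eta$. By Cauchy–Schwarz and (7),
$$T^r\int_{Q_{1/T}}|\varphi_{n_2}\varphi_{n_3}|\,dt\le C_rc^* .$$
Therefore $c_n(T)\le(3+C_r^2)\eta c^*+C_r(2RT/a_{n_1})^r$. Since $a_n\le Da_{n_i}$, the numbers $d_n=a_n^rc_n(T)$ satisfy
$$d_n\le\tfrac12\max_id_{n_i}+C_r(2RTD)^r .$$
They are bounded, by induction. ∎

We record three consequences. Define
$$\|f\|_*=\sum_{z\in\mathbb Z^r}\sup_{z+[0,1]^r}|f|,\qquad \varphi_n^w(t)=\mathbb E\big[w([Z_n])e^{i\langle t,F(Z_n)\rangle}\big]\quad(w\in C(\mathbb S)).$$
Conditioning on $A_2,A_3$ gives
$$a_n^r\,\mathbb E|f(S_n-y)|\le C\|f\|_* . \tag{9}$$
If an event $E$ is determined by two of the blocks, the argument for (8) gives
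$$a_n^r\,\mathbb E\big[\mathbf 1_E\,|f(L_\Phi(Z_n)-y)|\big]\le C\,\mathbb P(E)\|f\|_* . \tag{10}$$
Here $C$ does not depend on $n,y,f,E$ or $\Phi$. Finally, (7) gives, for all $T$ and $w$,
$$\int_{Q_T}|\varphi_n^w|^2dt=O(a_n^{-r}). \tag{11}$$

## 5. Qualitative Fourier estimates

For $w\in C(\mathbb S)$ and $t\in\mathbb R^r$, define $w_t(m)=e^{i\langle t,F(m)\rangle}w([m])$ on $\mathcal E$, and put
$$P_tw(x)=\mathbb E\,w_t(g_1x)\qquad(x\in\mathbb S).$$
Then $P_t$ has norm at most one on $C(\mathbb S)$. We have $P_t^nw(x)=\mathbb Ew_t(Z_nx)$ and $\varphi_n^w(t)=P_t^nw(\mathrm{Id})$. The map $t\mapsto P_t$ is norm continuous, because
$$\|P_t-P_s\|\le\mathbb E\min\big(2,\ r|t-s|\,\ell(g_1)\big).$$

For fixed $t$ and $w$, the sequence $(P_t^nw)_n$ is equicontinuous. Indeed,
$$|P_t^nw(x)-P_t^nw(x')|\le\mathbb E\big|w_t([Z_n]x)-w_t([Z_n]x')\big| .$$
Suppose that $\|x-x'\|\le\varepsilon/2$, using the maximum norm over components. Outside an event of probability at most $r\tau(\varepsilon)$, both arguments lie in the compact set $\{m:\varepsilon/2\le\|m^{(j)}\|\le1\text{ for all }j\}$. Their distance is at most $\|x-x'\|$, and $w_t$ is uniformly continuous on that set.

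Thus $P_t$ has relatively compact orbits. The Jacobs–de Leeuw–Glicksberg theorem [9, Chapter 16] gives
$$C(\mathbb S)=\overline{\operatorname{span}}\{w:P_tw=\zeta w\text{ for some }|\zeta|=1\}\ \oplus\ \{w:\|P_t^nw\|_\infty\to0\}. \tag{12}$$

**Lemma 7.** For every $w\in C(\mathbb S)$, we have $\varphi_n^w\to0$ uniformly on compact subsets of $\mathbb R^r\setminus\{0\}$.

*Proof.* The functions $t\mapsto\|P_t^nw\|_\infty$ are continuous, and nonincreasing in $n$. By Dini's theorem and (12), it suffices to show that $P_t$ has no eigenvalue of modulus one when $t\ne0$.

Suppose that $P_tw=\zeta w$ with $|\zeta|=\|w\|_\infty=1$. Put $W=w_t$ and $\mathcal Y=\{m\in\mathcal E:|W(m)|=1\}$, a nonempty set. For $m\in\mathcal Y$, the equality $\mathbb EW(g_1m)=\zeta W(m)$ forces $W(gm)=\zeta W(m)$ for $\mu$-almost every $g$. By continuity this holds for all $g\in\operatorname{supp}\mu$. So $\mathcal Y$ is $\Gamma$-invariant.

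If $g$ is a product of $l$ elements of the support, it follows that
$$W(e^sgm)=e^{i\langle t,s\rangle}\zeta^lW(m)\qquad(m\in\mathcal Y).$$
Passing to limits along subsequences, we find for each $c\in\mathcal C$ a number $\chi(c)$ of modulus one such that
$$W(cm)=\chi(c)W(m)\qquad\text{whenever }m\in\mathcal Y\text{ and }cm\in\mathcal E. \tag{13}$$

Such an $m$ always exists. Fix $m_0\in\mathcal Y$, and apply Lemma 3 with $\eta=1/4$ to the type 1 observable with parameters $[c]$ and $[m_0]$. It gives $g\in\Gamma$ with $cgm_0\in\mathcal E$, and we take $m=gm_0$.

So (13) determines $\chi(c)$. It also shows that $\chi$ is continuous, since the same $m$ works in a neighbourhood of $c$. If $cc'\in\mathcal E$, choose $m\in\mathcal Y$ with $cc'm\in\mathcal E$. Then $c'm\in\mathcal Y$, and (13) gives $\chi(cc')=\chi(c)\chi(c')$.

Thus $\chi$ is a character of frequency $t$ that equals $\zeta$ on $\operatorname{supp}\mu$. This contradicts (N). ∎

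**Lemma 8.** For every $w\in C(\mathbb S)$,
$$\mathfrak d(w):=\lim_{\beta\to0}\limsup_{n\to\infty}\sup_{|t|\le\beta}\big|\varphi_n^w(t)-\varphi_n^w(0)\varphi_n(t)\big|=0 .$$

*Proof.* The map $\mathfrak d$ is a seminorm bounded by $2\|\cdot\|_\infty$. By (12) at $t=0$, two cases suffice.

First suppose that $\|P_0^lw\|_\infty\to0$. For $n\ge l$ we have $|\varphi_n^w(t)|\le\|P_t^lw\|_\infty$. Hence $\mathfrak d(w)\le2\|P_0^lw\|_\infty$, which tends to $0$.

Now suppose that $P_0w=\zeta w$ with $|\zeta|=1$. Then $H_n=\zeta^{-n}w([Z_n])$ is a bounded martingale, so $\epsilon_l=\sup_{n\ge l}\mathbb E|H_n-H_l|\to0$. We must bound
$$\big|\mathbb E[H_ne^{i\langle t,F(Z_n)\rangle}]-\mathbb EH_n\cdot\mathbb Ee^{i\langle t,F(Z_n)\rangle}\big| .$$
Write $Z_n=Z'Z_l$, with $Z'$ independent of $Z_l$. Replacing $H_n$ by $H_l$ costs at most $2\epsilon_l$. Replacing $F(Z_n)$ by $F(Z')$ costs at most $2\|w\|_\infty\mathbb E\min(2,r\beta\ell(Z_l))$. The resulting expression is zero, by independence. Letting $\beta\to0$ gives $\mathfrak d(w)\le2\epsilon_l$ for every $l$. ∎

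Use Lemmas 5 and 8 on $R/a_n\le|t|\le\beta$ with $\beta$ small, and Lemma 7 on $\beta\le|t|\le T$. For all $w$ and $T$ this gives
$$\lim_{R\to\infty}\limsup_{n\to\infty}\ \sup_{R/a_n\le|t|\le T}|\varphi_n^w(t)|=0. \tag{14}$$

## 6. Proof of Theorem 1

Write $\mathbf x=(x_1,x_2,x_3)$ for the triple of normalized blocks.

**Proposition 9.** For every $U\in C_c(\mathbb S^3\times\mathbb R^r)$,
$$\sup_y\Big|a_n^r\,\mathbb EU(\mathbf x,S_n-y)-p\Big(\frac{y-b_n}{a_n}\Big)\,\mathbb E\int U(\mathbf x,z)\,dz\Big|\longrightarrow0 .$$
The convergence is uniform over any sup-norm compact family of functions $U$ supported in a common compact set.

*Proof.* By (9) and the boundedness of $p$, both terms are bounded by a constant times $\big\|\sup_{\mathbb S^3}|U|\big\|_*$. The last assertion therefore follows from the first. By the same bound and Stone–Weierstrass, we may assume $U=w_1\otimes w_2\otimes w_3\otimes f$ with $f\in C_c(\mathbb R^r)$.

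Let $k$ be a Schwartz function with integral one and compactly supported Fourier transform, and put $k_\varepsilon=\varepsilon^{-r}k(\cdot/\varepsilon)$. Every translate of $f$ has $\|\cdot\|_*$-norm at most $2^r\|f\|_*$. Dominated convergence gives
$$\|f*k_\varepsilon-f\|_*\le\int|k(z)|\,\|f(\cdot-\varepsilon z)-f\|_*\,dz\longrightarrow0 .$$
So we may instead assume that $f$ is a Schwartz function whose transform $\hat f(t)=\int f(z)e^{-i\langle t,z\rangle}dz$ is supported in some $Q_T$. By independence of the blocks,
$$a_n^r\,\mathbb EU(\mathbf x,S_n-y)=\frac{a_n^r}{(2\pi)^r}\int_{Q_T}\hat f(t)e^{-i\langle t,y\rangle}\prod_{l=1}^3\varphi_{n_l}^{w_l}(t)\,dt. \tag{15}$$

*The region $|t|>R/a_n$.* Here $|t|>R/(Da_{n_1})$. Apply Cauchy–Schwarz and (11) to the second and third factors. The contribution of this region is at most
$$C\sup_{R/(Da_{n_1})\le|t|\le T}|\varphi_{n_1}^{w_1}(t)|,$$
with $C$ independent of $R,n,y$. By (14), this tends to $0$ as $n\to\infty$ and then $R\to\infty$.

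*The region $|t|\le R/a_n$.* Put $t=s/a_n$ and $m_n=\prod_l\mathbb Ew_l(x_l)$. Lemma 8, (5) and (W) give, uniformly for $|s|\le R$,
$$\prod_l\varphi_{n_l}^{w_l}(s/a_n)=m_n\varphi_n(s/a_n)+o(1)=m_ne^{i\langle s,b_n\rangle/a_n}\psi(s)+o(1).$$
The contribution of this region to (15) is therefore, uniformly in $y$,
$$m_n\hat f(0)\,(2\pi)^{-r}\int_{Q_R}\psi(s)e^{-i\langle s,y-b_n\rangle/a_n}ds+o(1).$$
Since $\psi$ is integrable, letting $R\to\infty$ and using Fourier inversion completes the proof. ∎

*Proof of Theorem 1.* Fix $\eta>0$, and take $\delta$ from Lemma 3. Let $\vartheta:[0,\infty)\to[0,1]$ be continuous, equal to $0$ on $[0,\delta/2]$ and to $1$ on $[\delta,\infty)$. For $\mathbf a=(a,b,c)\in\mathbb S^3$, put
$$\theta_\Phi(\mathbf a)=\vartheta\big(\min_j\Phi_j((abc)^{(j)})\big),\qquad U_\Phi(\mathbf a,z)=\theta_\Phi(\mathbf a)\,w([abc])\,f\big(z+L_\Phi(abc)\big),$$
with $U_\Phi=0$ where $\theta_\Phi=0$.

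The function $U_\Phi(\mathbf a,z)$ is jointly continuous in $(\Phi,\mathbf a,z)$ and vanishes for $z$ outside a fixed compact set. So Proposition 9 applies uniformly in $\Phi$. By (3) and translation invariance of Lebesgue measure, it gives
$$a_n^r\,\mathbb E\big[\theta_\Phi(\mathbf x)w([Z_n])f(L_\Phi(Z_n)-y)\big]=p\Big(\frac{y-b_n}{a_n}\Big)\,\mathbb E\big[\theta_\Phi(\mathbf x)w([Z_n])\big]\int f+o(1),$$
uniformly in $\Phi$ and $y$.

For large $n$, Lemma 3 gives $1-\theta_\Phi(\mathbf x)\le\sum_i\mathbf 1_{E_i}$. By (10), removing $\theta_\Phi$ changes the left side by at most $3C\eta\|w\|_\infty\|f\|_*$. It changes the right side by at most $3\eta\|p\|_\infty\|w\|_\infty\|f\|_1$. The constant $C$ does not depend on $\eta$, so we may let $\eta\to0$. ∎

## 7. Non-arithmeticity

It remains to verify (N). This is a property of the support of $\mu$. Statements of this kind go back to Benoist [2] and also underlie [11, 12]; we prove the form we need.

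**Proposition 10.** Let $r=1$ and let $V$ be real. If $\Gamma$ is strongly irreducible and has unbounded image in $PGL(V)$, then every character of $\mathcal C$ has frequency zero.

*Proof.* **Step 1: structure theory.** Rescale the elements of $\Gamma$ so that $|\det|=1$. This does not change $\mathcal C$. Let $G^\circ$ be the Zariski identity component of the Zariski closure of $\Gamma$. Then $\Gamma^\circ=\Gamma\cap G^\circ$ is Zariski dense in $G^\circ$. The group $G^\circ$ is noncompact and acts irreducibly, so it is reductive. Its centre is compact, by Schur's lemma.

We use the following standard facts [4, Chapter 6].

* The Zariski dense semigroup $\Gamma^\circ$ contains a loxodromic element $\gamma$ (Benoist–Labourie, Prasad; apply their theorem to the adjoint group). For a suitable Iwasawa decomposition, $\gamma=m\exp H$, where $H$ lies in the open Weyl chamber and $m$ lies in the compact centralizer $M$ of $A=\exp\mathfrak a$.
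* There is a Euclidean structure on $V$ for which $G^\circ$ is stable under transposition, $H$ is symmetric and $M$ is orthogonal (Mostow). We use this structure; the notion of character does not depend on it.
* The top eigenspace $V^+$ of $H$ is the highest restricted weight space. The big Bruhat cell $N^-MAN^+$ is Zariski dense in $G^\circ$.

Since $H\ne0$ has trace zero, it has at least two eigenvalues. Let $\alpha>\alpha'$ be the two largest, with orthogonal spectral projections $\Pi$ and $\Pi'$. Write $\bar g=\Pi g\Pi$, viewed as an endomorphism of $V^+$.

For $n^\pm\in N^\pm$ we have $n^+\Pi=\Pi=\Pi n^-$, and $A$ acts on $V^+$ by scalars. Thus $\bar g^{\,T}\bar g$ is scalar on the big cell, and hence on all of $G^\circ$. So each $\bar g$ is either zero or a similarity of $V^+$.

Put $\gamma_n=e^{-n\alpha}\gamma^n$ and $\varepsilon_n=e^{-n(\alpha-\alpha')}$. Then
$$\gamma_n=m^n\Pi+\varepsilon_n\big(m^n\Pi'+o(1)\big). \tag{16}$$
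From now on, let $n\to\infty$ along a sequence for which $m^n\to\mathrm{Id}$. In particular $\gamma_n\to\Pi$.

Let $J$ be the set of nonzero $c$ in the closure of $\mathbb R_{>0}\Gamma^\circ$ such that $c=\Pi c\Pi$. It is a closed subsemigroup of $\mathbb R_{>0}\times O(V^+)$ containing $\mathbb R_{>0}\Pi$. A closed subsemigroup of a compact group is a group, so $J$ is a closed subgroup.

**Step 2: the kernel of a character.** Suppose that $\chi$ is a character of frequency $t\ne0$. Let $\mathfrak h\subset\mathbb R\Pi\oplus\mathfrak{so}(V^+)$ be the Lie algebra of $\ker(\chi|_J)$. Since $\chi(e^s\Pi)=e^{its}$, we have $\Pi\notin\mathfrak h$. Hence *$\mathfrak h$ contains no nonzero symmetric element.*

Take $g,h\in\Gamma^\circ$ with $\bar g,\bar h\ne0$. For large $n$, the elements
$$c_n=\Pi g\gamma_nh\Pi,\qquad c_n'=\bar g\,(\Pi\gamma_n\Pi)\,\bar h$$
belong to $J$. As $\chi(\Pi)=1$, both have character $\chi(g)\chi(\gamma_n)\chi(h)$. By (16), $\ker(\chi|_J)$ therefore contains
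$$(c_n')^{-1}c_n=\Pi+\varepsilon_n\big(B(g,h)+o(1)\big),\qquad B(g,h)=(\bar g\bar h)^{-1}\,\Pi g\Pi'h\Pi .$$
Raising this element to the power $\lfloor s/\varepsilon_n\rfloor$ and passing to the limit shows that $\exp(sB(g,h))$ lies in the kernel for every $s$. Thus $B(g,h)\in\mathfrak h$.

The map $B$ is rational and $\mathfrak h$ is a linear subspace. By Zariski density, $B(g,h)\in\mathfrak h$ for all $g,h\in G^\circ$ with $\bar g,\bar h\neq0$.

**Step 3: contradiction.** The conditions $\Pi g\Pi\neq0$ and $\Pi g\Pi'\ne0$ define Zariski open subsets of $G^\circ$. The first contains the identity, and the second is nonempty by irreducibility. Choose $g$ in both, and take $h=g^T$. Then $\bar g\bar h$ is a positive scalar, so $B(g,h)$ is a positive multiple of $(\Pi g\Pi')(\Pi g\Pi')^T$. This is a nonzero symmetric element of $\mathfrak h$, a contradiction. ∎

Now let $G$ be as in Theorem B. By [4, Chapter 6], there are irreducible proximal representations $\pi_1,\dots,\pi_r$ on Euclidean spaces with the following properties. Their highest weights form a basis of $\mathfrak a^*$. In the corresponding coordinates on $\mathfrak a$,
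$$\kappa(g)_j=\log\|\pi_j(g)\|,\qquad\lambda(g)_j=\log\rho(\pi_j(g)),\qquad\sigma(g,\xi)_j=\log\|\pi_j(g)v_j(\xi)\|, \tag{17}$$
where the $v_j(\xi)$ are unit vectors. If $g$ is loxodromic, each $\pi_j(g)$ is proximal. Put $\pi=(\pi_1,\dots,\pi_r)$.

**Proposition 11.** If $\Gamma$ is Zariski dense in $G$, then $\pi_*\mu$ satisfies (I) and (N).

*Proof.* Condition (I) holds because $G$ is Zariski connected and each $\pi_j$ is irreducible.

Let $\chi$ be a character of frequency $t$, and let $g\in\Gamma$ be loxodromic. The limit $\Pi=\lim_ne^{-2n\lambda(g)}\pi(g)^{2n}$ exists in $\mathcal C$, and $\pi(g)^2\Pi=e^{2\lambda(g)}\Pi$. Hence $\chi(\pi(g))^2=e^{2i\langle t,\lambda(g)\rangle}$.

It follows that $e^{2i\langle t,\cdot\rangle}=1$ on all vectors $\lambda(gh)-\lambda(g)-\lambda(h)$ with $g,h,gh$ loxodromic in $\Gamma$. By Benoist's theorem ([2]; in this form, [4, Theorem 7.4]), these vectors generate a dense subgroup of $\mathfrak a$. So $t=0$. ∎

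## 8. Proof of Theorems A, B and C

*The complex case.* If $\mathbb K=\mathbb C$, first multiply each $g_i$ by an independent uniform scalar of modulus one. This changes neither $\|Z_n\|$ nor $Y_n$. The group generated by the new support contains the unit circle. Every maximal member of an invariant finite union of real subspaces is then a complex subspace. So the new semigroup is also strongly irreducible on $\mathbb R^{2d}$, and its image in $PGL_{2d}(\mathbb R)$ is unbounded. Hence (1) and Proposition 10 apply to it.

*Theorem C.* In the matrix setting, (I) and (W) are assumed, and (N) follows from Proposition 10. In the semisimple setting, apply Proposition 11 and (17) to $\pi_*\mu$.

Each $Y_n$ has the form $L_\Phi(Z_n)$ with $u=\mathrm{Id}$. For a vector norm $\|\cdot\|'$, use the matrix norm $m\mapsto\max_i\|me_i\|'$ and $M=ve_1^*$, where $(e_i)$ is an orthonormal basis.

Apply Theorem 1 with $w=1$, and replace $y$ by $y+b_n$. Finally, bound $\mathbf 1_B$ above and below by functions in $C_c(\mathbb R^r)$ whose integrals are arbitrarily close to $|B|$. Since $p$ is bounded, Theorem C follows.

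*Theorems A and B.* Under a second moment, the hypothesis of Theorem C holds with $a_n=\sqrt n$ and $b_n=n\lambda_\mu$, by [3, Theorems 1.1 and 4.16]. ∎

## References

1. P. G. Barrientos, D. Malicet, *Limit theorems for random matrix products with a simple top Lyapunov exponent*, arXiv:2610.12678.
2. Y. Benoist, *Propriétés asymptotiques des groupes linéaires II*, Adv. Stud. Pure Math. 26 (2000).
3. Y. Benoist, J.-F. Quint, *Central limit theorem for linear groups*, Ann. Probab. 44 (2016), 1308–1340.
4. Y. Benoist, J.-F. Quint, *Random Walks on Reductive Groups*, Springer, 2016.
5. P. Bougerol, J. Lacroix, *Products of Random Matrices with Applications to Schrödinger Operators*, Birkhäuser, 1985.
6. Z.-J. Cai, Q.-M. Shao, H. Xiao, Z.-S. Zhang, *Berry–Esseen bounds for products of random matrices under a $2+\delta$ polynomial moment*, arXiv:2610.33342.
7. T.-C. Dinh, L. Kaufmann, H. Wu, *Random walks on $SL_2(\mathbb C)$: spectral gap and limit theorems*, arXiv:2106.04019.
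8. T.-C. Dinh, L. Kaufmann, H. Wu, *Berry–Esseen bound and local limit theorem for the coefficients of products of random matrices*, arXiv:2110.09032.
9. T. Eisner, B. Farkas, M. Haase, R. Nagel, *Operator Theoretic Aspects of Ergodic Theory*, Springer, 2015.
10. I. Grama, J.-F. Quint, H. Xiao, *A zero-one law for invariant measures and a local limit theorem for coefficients of random walks on the general linear group*, Ann. Inst. H. Poincaré Probab. Statist. 58 (2022).
11. I. Grama, J.-F. Quint, H. Xiao, *Local limit theorem for the operator norm of products of random matrices*, arXiv:2607.19873.
12. Y. Guivarc'h, *On the spectrum of a large subgroup of a semisimple group*, J. Mod. Dyn. 2 (2008).
13. É. Le Page, *Théorèmes limites pour les produits de matrices aléatoires*, Lecture Notes in Math. 928, Springer, 1982.
14. J. Mei, Q. Liu, *Convergence to stable laws and a local limit theorem for products of positive random matrices*, arXiv:2505.07626.
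15. G. Merlet, *Limit theorems for iterated random topical operators*, arXiv preprint, March 2005.
16. A. Péneau, *Convergence to stable laws for products of random matrices*, arXiv:2601.04863.
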